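\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage{titlesec}
\titlelabel{\thetitle. }
\usepackage[colorlinks=true]{hyperref}
\numberwithin{table}{section}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}{\widetilde{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}

\title{\Large A Near-Linear Time Algorithm for Subset Sum in Polynomial Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\small
The subset sum problem asks whether some of $n$ given positive integers add up
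to a target $t$. It can be solved in $\tO(n+t)$ time with a table of about $t$
entries, or in polynomial space and $\tO(nt)$ time, where $\tO$ suppresses
polylogarithmic factors. We show that one algorithm can have both advantages.
We present a randomized algorithm that takes $\tO(n+t)$ time and
$\tO(\min\{n^{24},\,n\sqrt{t}\})$ space. To our knowledge, it is the first
algorithm for the problem that runs in near-linear time and polynomial space.
Under the Strong Exponential Time Hypothesis its dependence on $t$ is
essentially optimal, even among algorithms with unlimited space. Its only random
choice is a prime, modulo which it counts the solutions. As a consequence, the
solutions can be counted exactly and deterministically in $\tO(nt)$ time and
polynomial space.
\end{abstract}

\section{Introduction}

An instance of the \emph{subset sum problem} is a multiset $S$ of $n$ positive
integers together with a target $t$, and the task is to tell whether the
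elements of some subset of $S$ add up to $t$. Bellman's dynamic program takes
$O(nt)$ time \cite{Bellman}. Koiliaris and Xu lowered this to $\tO(\sqrt{n}\,t)$
\cite{KX}, and Bringmann lowered it to $\tO(n+t)$ with randomization
\cite{Bringmann}. Jin and Wu reached the same bound with formal power series
\cite{JinWu}, and Chan recently reached it deterministically \cite{Chan}. Little
room is left: an algorithm with running time $t^{1-\varepsilon}2^{o(n)}$ would
refute the Strong Exponential Time Hypothesis \cite{ABHS}.

All of these algorithms keep a table with about $t$ entries, which may be
exponential in the length of the input. The recent algorithms of Jin and Mao
\cite{JinMao} and of Chen, Mao and Zhang \cite{CMZ} run in
$O(n+w^{1+o(1)})$ time, where $w=\max S$, but they too work with tables of
pseudopolynomial size.

\begin{table}[t]
\def\arraystretch{1.3}
\centering\small
\begin{tabular}{m{4.3cm} l l m{3.5cm}}
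\hline
\textbf{Result} & \textbf{Time} & \textbf{Space} & \textbf{Comments}\\
\hline\hline
Bellman \cite{Bellman} & $O(nt)$ & $O(t)$ & deterministic\\
\hline
Koiliaris and Xu \cite{KX} & $\tO(\sqrt{n}\,t)$ & $\tO(t)$ & deterministic\\
\hline
Bringmann \cite{Bringmann}, Jin and Wu \cite{JinWu}, Chan \cite{Chan}
 & $\tO(n+t)$ & $\tO(t)$ & deterministic in \cite{Chan}\\
\hline
Lokshtanov and Nederlof \cite{LN} & $\tO(n^3t)$ & $\tO(n^2)$ & deterministic\\
\hline
Bringmann \cite{Bringmann} & $\tO(nt)$ & $\tO(n)$ & randomized, under ERH\\
\hline
Jin, Vyas and Williams \cite{JVW} & $\tO(nt)$ & $\tO(1)$ & randomized\\
 & $\tO(n^2t)$ & $\tO(1)$ & deterministic\\
 & $\tO((n+t)k)$ & $\tO(t/k)$ & $1\le k\le\min\{n,t\}$\\
\hline
\textbf{this paper} & $\tO(n+t)$ & $\tO(\min\{n^{24},n\sqrt t\})$
 & Theorem~\ref{thm:main}\\
\hline
\end{tabular}
\caption{\small Time and working space of pseudopolynomial algorithms for subset
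sum with $n$ elements and target $t$. ERH is the Extended Riemann Hypothesis.}
\label{tab:results}
\end{table}

\subsection{Subset sum in small space.}

Lokshtanov and Nederlof discovered that the table is not needed. They solved the
problem in $\tO(n^3t)$ time and polynomial space \cite{LN}, and Kane found a
related algorithm that uses logarithmic space \cite{Kane}. Bringmann brought the
time for polynomial space down to $\tO(nt)$, under the Extended Riemann
Hypothesis \cite{Bringmann}. Jin, Vyas and Williams removed the hypothesis and
reduced the space to polylogarithmic \cite{JVW}. They also gave a tradeoff
between time and space, but it reaches near-linear time only when the space is
near-linear in $t$. See Table~\ref{tab:results}.

Thus the speedups over Bellman's algorithm have required a large table, and the
algorithms in polynomial space have been no faster than Bellman's. This raises
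the question of whether near-linear time is possible in polynomial space.

\subsection{Our contributions.}

We answer this question affirmatively. Our main result (Theorem~\ref{thm:main})
is a randomized algorithm for subset sum that takes
\[
 \tO(n+t)\ \text{time}\qquad\text{and}\qquad
 \tO\bigl(\min\{n^{24},\,n\sqrt t\}\bigr)\ \text{space}.
\]
It never accepts an instance without a solution, and it needs no unproven
hypothesis. The first space bound is polynomial in the input length. The second
is polynomially smaller than $t$ whenever $n\le t^{1/2-\varepsilon}$.

The core of the algorithm is deterministic: it counts the solutions modulo a
given prime of polynomial magnitude. Running it for several primes gives the
exact count in $\tO(nt)$ time and polynomial space. This is the running time of
the counting algorithm of Koiliaris and Xu \cite{KX}, without its table.
Table~\ref{tab:contribution} compares these results with earlier work. The
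earlier algorithms in its last two rows use much less space than ours. The gain
there is in the running time.

\begin{table}[t]
\def\arraystretch{1.3}
\centering\small
\begin{tabular}{l c c}
\hline
\textbf{Setting} & \textbf{Previously} & \textbf{This paper}\\
\hline\hline
space, in near-linear time & $\tO(t)$ & $\tO(\min\{n^{24},n\sqrt t\})$\\
\hline
randomized time, in polynomial space & $\tO(nt)$ & $\tO(n+t)$\\
\hline
deterministic time, in polynomial space & $\tO(n^2t)$ & $\tO(nt)$\\
\hline
\end{tabular}
\caption{\small The new bounds and the best earlier bounds known to us.}
\label{tab:contribution}
\end{table}

\subsection{Sketch of techniques.}

The number of solutions is the coefficient of $y^t$ in $\prod_{x\in S}(1+y^x)$.
A coefficient is a weighted sum of values of the polynomial, and such a sum can
be accumulated without storing its terms \cite{LN,Kane}. There are two obstacles
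to doing this quickly. The degree can be as large as $nt$, and each value costs
$n$ operations. Color coding removes the first obstacle \cite{Bringmann,JVW},
but not the second. We replace the product by a polynomial of degree $\tO(t)$
that can be evaluated in polylogarithmic \emph{amortized} time, in batches of
polynomial size.

\paragraph{Sketch for the large elements.}
Consider the elements above $t/n$. Like Jin and Wu \cite{JinWu}, we take the
logarithm of their product. It has at most $n^2$ terms of degree at most $t$. We
split these terms into dyadic ranges by degree, as Koiliaris and Xu \cite{KX}
and Bringmann \cite{Bringmann} split the input, and we exponentiate each range
only as far as is needed to reach degree $t$. This gives $O(\log t)$ factors of
degree at most $2t$. Each is a fixed polynomial applied to a sparse one, which
makes it cheap to evaluate in batches.

\paragraph{Sketch for the small elements.}
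The product over the other elements has degree at most $t$, but its logarithm
can have far too many terms. We evaluate it in characteristic $p$, for a prime
$p$ of polynomial magnitude, modulo $(y-g)^p=y^p-g^p$. This ring can be viewed
in two ways. As a ring of truncated power series, it lets us recover the product
from its logarithmic derivative. As the group ring of a cyclic group, it shows
that each element of $S$ contributes to that derivative a geometric sequence,
permuted by a multiplication modulo $p$.

Folded into a square matrix, such a sequence has rank one except for a single
carry, and the carry is a comparison between a row and a column. We handle the
comparisons with Matou\v{s}ek's technique for dominance products
\cite{Matousek}. What remains is one product of thin matrices, which takes
near-linear time by a theorem of Coppersmith \cite{Coppersmith}. Williams
\cite{Williams} used that theorem in a similar role, to amortize many
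evaluations.

\paragraph{Paper organization.}
Section~\ref{sec:formula} constructs the polynomial of near-linear degree.
Section~\ref{sec:expand} evaluates it on one batch. Section~\ref{sec:algorithm}
assembles the batches and proves the main theorem. Section~\ref{sec:apps} gives
applications and states what remains open.

\section{A polynomial of near-linear degree}
\label{sec:formula}

\subsection{Notations.}

We use a word RAM whose words have logarithmically many bits. The notation $\tO$
hides factors polylogarithmic in the parameters $n$, $t$, $p$ and $T$. The space
used by a subroutine is at most its running time, and we free it when the
subroutine returns. We write $\log$ for the logarithm to base~2.

We assume that $n,t\ge2$ and that no element of $S$ exceeds $t$. Copies of the
same integer count as different elements. The coefficient of $y^s$ in a
polynomial $F$ is denoted by $[y^s]F$. Let
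\[
 \Pi_S(y)=\prod_{x\in S}(1+y^x),\qquad N_S(t)=[y^t]\Pi_S,\qquad
 E_k(v)=\sum_{j=0}^{k}\frac{v^j}{j!}.
\]
So $N_S(t)$ is the \emph{number of solutions}, and $E_k$ is the \emph{truncated
exponential}. The latter is defined over the prime field $\F_p$ when $k<p$.

\begin{definition}
Let $p$ be a prime. A \emph{$p$-compact formula of degree less than $T$} is an
expression
\begin{equation}\label{eq:compact}
 F(y)=\prod_{i=1}^{b}\bigl(1+y^{x_i}\bigr)\cdot
      \prod_{\ell=1}^{L}E_{k_\ell}\bigl(G_\ell(y)\bigr)
\end{equation}
over $\F_p$ with the following properties:
\begin{enumerate}
\item[(i)] $b\le p^{1/24}$, the $x_i$ are positive integers, and $L=O(\log(pT))$;
\item[(ii)] each $k_\ell$ is less than $p$, and each polynomial $G_\ell$ is given
as a list of at most $p$ terms;
\item[(iii)] the degree of $F$, the $x_i$, and the exponents in the lists are
less than $T$.
\end{enumerate}
\end{definition}

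Such a formula occupies $\tO(p)$ space, however large its degree is.

\subsection{Truncating the large elements.}

\begin{lemma}\label{lem:truncate}
Let $\lambda>0$, let $B$ be a multiset of integers in $(\lambda,t]$, and let
$p>2t/\lambda$ be a prime. There are at most $\log t+1$ pairs $(k_\ell,G_\ell)$,
with $k_\ell<p$ and $G_\ell\in\F_p[y]$, such that
\[
 \prod_\ell E_{k_\ell}(G_\ell)\equiv\Pi_B \pmod{y^{t+1}}
\]
and each factor on the left has degree at most $2t$. The $G_\ell$ have at most
$|B|\,t/\lambda$ terms in total, and each term can be written down in $\tO(1)$
time.
\end{lemma}

\begin{proof}
We first work in $\Q[[y]]$, where
$\ln\Pi_B=\sum_{x\in B}\sum_{j\ge1}(-1)^{j-1}y^{jx}/j$. Keep the terms with
$jx\le t$. Each $x\in B$ contributes fewer than $t/\lambda$ of them. For each
$\ell\ge0$ with $\lambda/2<2^\ell\le t$, let $G_\ell$ be the sum of the kept
terms with $2^\ell\le jx<2^{\ell+1}$, and let $k_\ell=\floor{t/2^\ell}$. Every
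kept term belongs to exactly one $G_\ell$, so
$\Pi_B\equiv\prod_\ell\exp(G_\ell)$ modulo $y^{t+1}$.

The power $G_\ell^k$ is divisible by $y^{k2^\ell}$, and hence by $y^{t+1}$ when
$k>k_\ell$. So $\exp(G_\ell)$ may be replaced by $E_{k_\ell}(G_\ell)$, whose
degree is at most $k_\ell2^{\ell+1}\le2t$. All denominators are products of
integers less than $2t/\lambda<p$, so the congruence can be reduced modulo~$p$.
\end{proof}

\begin{lemma}\label{lem:formula}
Given $S$, $t$ and a prime $p>\min\{n^{24},\,2n\sqrt t\}$, one can construct in
$\tO(p)$ time a $p$-compact formula $F$, of degree less than $T=O(t\log t)$,
such that $[y^t]F=N_S(t)\bmod p$.
\end{lemma}

\begin{proof}
For a threshold $\lambda$, let $A$ consist of the elements of $S$ that are at
most $\lambda$, and let $B$ consist of the others. Then $\Pi_S=\Pi_A\Pi_B$.

If $p>n^{24}$, take $\lambda=t/n$. The product $\Pi_A$ has degree at most $t$
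and at most $n\le p^{1/24}$ factors, and we keep it as the first product in
\eqref{eq:compact}. Since $2t/\lambda=2n<p$, Lemma~\ref{lem:truncate} applies to
$B$, and it produces at most $n^2<p$ terms.

Otherwise $p>2n\sqrt t$, and we take $\lambda=\sqrt t$. Now $\Pi_A$ has degree
at most $n\sqrt t$, so divide and conquer with fast multiplication expands it in
$\tO(p)$ time. Reduce it modulo $y^{t+1}$ and write the result as $1+G=E_1(G)$.
Again Lemma~\ref{lem:truncate} applies to $B$, and it produces at most
$n\sqrt t<p$ terms. In this case $b=0$.

In both cases $F\equiv\Pi_S$ modulo $y^{t+1}$, and $\deg F\le t+2t(\log t+1)$.
\end{proof}

\section{Expanding a compact formula at a point}
\label{sec:expand}

\subsection{Notations.}

In this section $\K$ is a finite field of characteristic $p$ and of
polylogarithmic degree over $\F_p$. An arithmetic operation in $\K$ takes
$\tO(1)$ time, and so does raising an element to any of the exponents used
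below. Since $u^p-1=(u-1)^p$ in characteristic $p$, we have the ring
\[
 R=\K[u]/(u^p-1)=\K[z]/(z^p),\qquad z=u-1.
\]
Differentiation with respect to $z$, which is the same as differentiation with
respect to $u$, is well defined on $R$ because $(z^p)'=0$. For $f\in R$ we write
$f|_{z=0}$ for its constant term in $z$. The element $f$ is a unit exactly when
this term is nonzero.

The \emph{expansion} of $F\in\F_p[y]$ at a point $g\in\K^*$ is the element
$F(gu)$ of $R$. For $0\le r<p$ its coefficients are
\begin{equation}\label{eq:expansion}
 [u^r]F(gu)=\sum_{s\equiv r\ (\mathrm{mod}\ p)}\bigl([y^s]F\bigr)\,g^s.
\end{equation}

We use two known results. The first collects standard algorithms for polynomials
and power series \cite{BrentKung,GG}. They apply here because they divide only
by the integers $1,\dots,p-1$.

\begin{fact}\label{fact:series}
Each of the following takes $\tO(p)$ time:
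\begin{enumerate}
\item[(i)] multiplying two elements of $R$, or inverting a unit;
\item[(ii)] converting between the bases $\{u^r\}$ and $\{z^r\}$ of $R$;
\item[(iii)] given $U,V\in R$ and $c\in\K$, finding the unique $f\in R$ with
$f|_{z=0}=c$ and $f'\equiv Uf+V\pmod{z^{p-1}}$.
\end{enumerate}
\end{fact}

In (iii), comparing coefficients of $z^{j-1}$ determines $j\cdot[z^j]f$ from the
lower coefficients of $f$, for $1\le j<p$. This gives uniqueness. The solution is
$f=e\cdot(c+\int V/e)$, where $e=\exp(\int U)$.

\begin{fact}[Coppersmith \cite{Coppersmith}; see the exposition in
\cite{Williams}]\label{fact:rect}
If $m\le N^{0.172}$, then the integer product of an $N\times m$ matrix and an
$m\times N$ matrix with entries in $\{0,1\}$ can be computed deterministically
in $N^2(\log N)^{O(1)}$ time.
\end{fact}

Every element of $\K$ is a $0/1$ combination of $\tO(1)$ fixed elements. Hence
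matrices of the same shapes over $\K$ can be multiplied in $\tO(N^2)$ time.

\subsection{Truncated exponentials.}

\begin{lemma}\label{lem:exp}
Given $g\in\K^*$, an integer $k<p$ and a polynomial $G$ with at most $p$ terms,
the expansion of $E_k(G)$ at $g$ can be computed in $\tO(p)$ time.
\end{lemma}

\begin{proof}
A term $cy^s$ of $G$ contributes $cg^su^{s\bmod p}$ to $W=G(gu)$, so $W$ is
obtained in $\tO(p)$ time. Let $f=E_k(W)$. The identity $E_k'(v)=E_k(v)-v^k/k!$
gives
\[
 f'=W'f-W'W^k/k!.
\]
Compute $W^k$ by repeated squaring, and compute $f|_{z=0}=E_k(W|_{z=0})$ with
$O(k)$ operations in $\K$. Then $f$ is found by Fact~\ref{fact:series}(iii).
\end{proof}

\subsection{Sums of permuted geometric sequences.}

The next lemma adds up $b$ sequences of length $p$ in roughly the time it takes
to write down one of them.

\begin{lemma}\label{lem:geometric}
Let $1\le b\le p^{1/24}$. Given $c_i\in\K$, $\beta_i\in\K^*$ and integers
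$a_i\in[0,p)$, for $i=1,\dots,b$, one can compute all of the values
\[
 v(r)=\sum_{i=1}^b c_i\,\beta_i^{\,(a_ir\bmod p)},\qquad 0\le r<p,
\]
in $\tO(p)$ time.
\end{lemma}

\begin{proof}
Let $N=\ceil{\sqrt p}$ and write $r=j+Nk$ with $0\le j,k<N$. We compute the
$N\times N$ matrix whose entry in row $j$ and column $k$ is $v(j+Nk)$.

Fix $i$ and drop it from the notation. Put $e_j=aj\bmod p$ and $f_k=aNk\bmod p$.
The contribution of $i$ to the entry $(j,k)$ is
\[
 \begin{cases}
  c\,\beta^{e_j}\cdot\beta^{f_k} & \text{if } e_j+f_k<p,\\
  c\,\beta^{e_j}\cdot\beta^{f_k-p} & \text{if } e_j+f_k\ge p.
 \end{cases}
\]
Give row $j$ the key $e_j+\frac12$ and column $k$ the key $p-f_k$. The second
case occurs exactly when the key of the row is the larger one. Sort the rows and
columns together by key, and cut the sorted list into at most $b$ consecutive
blocks with at most $\ceil{2N/b}$ members each.

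For each block define two vectors $P,Q\in\K^N$. Let $P_j=c\beta^{e_j}$ if row
$j$ is in the block, and $P_j=0$ otherwise. Let $Q_k$ be $\beta^{f_k-p}$, $0$ or
$\beta^{f_k}$, according as column $k$ lies before, in, or after the block. The
sum of the matrices $PQ^{\mathsf T}$ over all blocks agrees with the
contribution of $i$ at every entry whose row and column are in different blocks.
It is zero at the other entries, and there are at most $N\ceil{2N/b}$ of those.

Over all $i$, we obtain at most $b^2\le p^{1/12}\le N^{1/6}$ matrices of rank at
most one. Their vectors are built in $\tO(b^2N)$ time. Their sum is a single
matrix product with inner dimension at most $N^{1/6}$, which takes $\tO(N^2)$
time by Fact~\ref{fact:rect}. The missing contributions number at most
$bN\ceil{2N/b}=O(N^2)$, and we add them one at a time. Since $N^2=O(p)$, the
lemma follows.
\end{proof}

\subsection{Products of binomials.}

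A point $g\in\K^*$ is \emph{regular} for the formula \eqref{eq:compact} if
$g^{x_i}\ne-1$ for $i=1,\dots,b$.

\begin{lemma}\label{lem:binomials}
If $b\le p^{1/24}$ and $g$ is regular, then the expansion of
$\prod_{i=1}^b(1+y^{x_i})$ at $g$ can be computed in $\tO(p)$ time.
\end{lemma}

\begin{proof}
Let $\beta_i=-g^{x_i}$, so that the expansion is $f=\prod_i(1-\beta_iu^{x_i})$.
Regularity says that $\beta_i\ne1$. Hence every factor is a unit of $R$, and
\begin{equation}\label{eq:logder}
 u\,\frac{f'}{f}=\sum_{i=1}^b x_i\Bigl(1-\frac{1}{1-\beta_iu^{x_i}}\Bigr).
\end{equation}
The terms with $p\mid x_i$ vanish. For each other term let $a_i$ be the inverse
of $x_i$ modulo $p$. We have $1-\beta_i^p=(1-\beta_i)^p\ne0$. Since $u^p=1$, the
formula for a geometric sum gives
\[
 \frac{1}{1-\beta_iu^{x_i}}
 =\frac{1}{1-\beta_i^p}\sum_{j=0}^{p-1}\beta_i^{\,j}u^{jx_i}
 =\frac{1}{1-\beta_i^p}\sum_{r=0}^{p-1}\beta_i^{\,(a_ir\bmod p)}u^r.
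\]
So Lemma~\ref{lem:geometric}, with $c_i=x_i/(1-\beta_i^p)$, computes the right
side of \eqref{eq:logder} in the basis $\{u^r\}$. Dividing by $u$ gives
$U=f'/f$. We also know that $f|_{z=0}=\prod_i(1-\beta_i)$. Now
Fact~\ref{fact:series}(iii), with $V=0$, recovers $f$.
\end{proof}

Multiplying the results of Lemmas~\ref{lem:exp} and~\ref{lem:binomials} in $R$
gives the following.

\begin{corollary}\label{cor:expand}
The expansion of a $p$-compact formula at a regular point can be computed in
$\tO(p)$ time.
\end{corollary}

\section{The algorithm}
\label{sec:algorithm}

\subsection{Finding regular points.}

We will use whole cosets of the multiplicative group of a subfield
$\F_q\subseteq\K$. If $\gamma^{x_i}\notin\F_q$ for all $i$, then every point of
$\gamma\F_q^*$ is regular. Indeed, $(\gamma h)^{x_i}=-1$ with $h\in\F_q^*$ would
give $\gamma^{x_i}=-h^{-x_i}\in\F_q$. The next lemma supplies such elements
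$\gamma$ deterministically. Its proof is a counting argument of the kind used in
\cite{AKS}.

\begin{lemma}\label{lem:regular}
Let $\K=\F_q(\theta)$ have degree greater than $\log T+1$ over $\F_q$, and let
$1\le x<T$. Then $(\theta+a)^x\in\F_q$ for at most $\log T$ values $a\in\F_p$.
\end{lemma}

\begin{proof}
Suppose that there are $j=\floor{\log T}+1$ such values, and consider the $2^j$
products of subsets of the corresponding elements $\theta+a$. They are distinct
monic polynomials in $\theta$, of degree less than the degree of $\K$ over
$\F_q$. So they are distinct in the group $\K^*/\F_q^*$. Each of them has order
dividing $x$ in this group. The group is cyclic, so it has at most $x$ such
elements. This contradicts $2^j>T>x$.
\end{proof}

\subsection{Extracting one coefficient.}

\begin{theorem}\label{thm:extract}
Let $F$ be a $p$-compact formula of degree less than $T$, where $T\ge2$ and
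$p\ge4\log^2T$. For any $t<T$, the coefficient $[y^t]F$ can be computed
deterministically in $\tO(T+p)$ time and $\tO(p)$ space.
\end{theorem}

\begin{proof}
\emph{The parameters.} Let $M$ be the first number in the sequence
$1,\,p-1,\,p^2-1,\dots$ for which $pM\floor{p/2}\ge T$. Consecutive numbers in
the sequence differ by a factor of at most $p+1$, so either $M=1$ or $pM\le4T$.
Put
\[
 Q=pM\qquad\text{and}\qquad J=\ceil{T/Q}\le\floor{p/2}.
\]
Note that $JM\le T/p+M=O(T/p+1)$.

If $M=p^m-1$, let $q=p^m$ and $H=\F_q^*$. If $M=1$, let $m=1$, $q=p$ and
$H=\{1\}$. In both cases $H$ is a subgroup of $\F_q^*$ of order $M$, and
$p\nmid M$. Choose a prime $D=O(\log T)$ with $D>\max\{m,\log T+1\}$. An
irreducible polynomial of any degree $d$ over $\F_p$ can be found
deterministically in $\sqrt p\,(d\log p)^{O(1)}$ time \cite{Shoup}. Find one of
degree $m$, which defines $\F_q$, and one of degree $D$. The second stays
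irreducible over $\F_q$ because $\gcd(m,D)=1$. Let $\theta$ be a root of it, and
let $\K=\F_q(\theta)$.

\emph{The points.} By Lemma~\ref{lem:regular}, at most $b\log T\le p/2$ values
$a\in\F_p$ satisfy $(\theta+a)^{x_i}\in\F_q$ for some $i$. Trying
$a=0,1,2,\dots$ in turn, we find $J$ other values in $\tO(b(J+b))=\tO(T+p)$
time. They give elements $\gamma_1,\dots,\gamma_J$ of the form $\theta+a$ such
that all points of the cosets $\gamma_jH$ are regular.

The powers $\gamma_1^Q,\dots,\gamma_J^Q$ are distinct. Indeed, taking $p$th
powers is injective, so $\gamma_j^Q=\gamma_k^Q$ implies
$(\gamma_j/\gamma_k)^M=1$. Then $\gamma_j/\gamma_k\in H\subseteq\F_q$, which
forces $j=k$.

\emph{The computation.} Let $t_0=t\bmod Q$, and define
\[
 \Phi(v)=\sum_{k=0}^{J-1}\bigl([y^{t_0+kQ}]F\bigr)\,v^k.
\]
The coefficient we want is $[v^{\floor{t/Q}}]\Phi$. The sum
$\sum_{h\in H}h^{s-t}$ equals $M$ if $M$ divides $s-t$, and equals $0$
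otherwise. As $M$ and $p$ are coprime, \eqref{eq:expansion} gives
\begin{equation}\label{eq:section}
 \frac1M\sum_{h\in H}h^{-t}\,[u^{t\bmod p}]F(\gamma_jhu)
 =\sum_{s\equiv t\ (\mathrm{mod}\ Q)}\bigl([y^s]F\bigr)\,\gamma_j^s
 =\gamma_j^{t_0}\,\Phi(\gamma_j^Q).
\end{equation}
For each $j$, accumulate the left side of \eqref{eq:section} by running through
$H$. Each expansion is computed by Corollary~\ref{cor:expand} and discarded
after use. This yields the values of $\Phi$ at $J$ distinct points. Since
$\deg\Phi<J$, fast interpolation \cite{GG} recovers $\Phi$ in $\tO(J)$ time.

There are $JM=O(T/p+1)$ expansions and each takes $\tO(p)$ time, so the total
time is $\tO(T+p)$. The memory holds the formula, the workspace of one
expansion, a counter for $H$, and $O(J)$ further elements of $\K$. This is
$\tO(p)$ space.
\end{proof}

\subsection{From counting to deciding.}

For a sufficiently large absolute constant $c$, let
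\[
 P=\ceil{\min\{n^{24},\,2n\sqrt t\}+c\,n\log^2(nt)}.
\]
We choose $c$ so that $P\ge4\log^2T$ for the bound $T$ of
Lemma~\ref{lem:formula}, and so that the interval $(P,2P]$ contains at least
$3n$ primes. The latter is possible by Chebyshev's estimates.
Lemma~\ref{lem:formula} and Theorem~\ref{thm:extract} immediately give the
following.

\begin{theorem}\label{thm:modp}
Given $S$, $t$ and a prime $p>P$, the number $N_S(t)\bmod p$ can be computed
deterministically in $\tO(t+p)$ time and $\tO(p)$ space.
\end{theorem}

\begin{theorem}[Main theorem]\label{thm:main}
There is a randomized algorithm that, given a multiset of $n$ positive integers
and a target $t$, decides the subset sum problem in
\[
 \tO(n+t)\ \text{time}\qquad\text{and}\qquad
 \tO\bigl(\min\{n^{24},\,n\sqrt t\}\bigr)\ \text{space}.
\]
It always rejects if there is no solution, and otherwise accepts with
probability at least $2/3$.
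\end{theorem}

\begin{proof}
If $P>t$, run Chan's algorithm \cite{Chan}. It takes $\tO(n+t)$ time, and hence
$\tO(n+t)=\tO(P)$ space.

Otherwise, list the primes in $(P,2P]$ with a sieve and pick one of them, $p$,
uniformly at random. Compute $N_S(t)\bmod p$ by Theorem~\ref{thm:modp}, and
accept if it is nonzero. This takes $\tO(t)$ time and $\tO(P)$ space. If there
is no solution, the residue is zero. If there is one, then $1\le N_S(t)\le2^n$,
so $N_S(t)$ is divisible by at most $n$ of the at least $3n$ primes in the
interval.
\end{proof}

Repeating the algorithm $O(\log(nt))$ times makes the error probability
polynomially small, with the same bounds.

\section{Applications and extensions}
\label{sec:apps}

\subsection{Exact counting and power indices.}

\begin{theorem}\label{thm:count}
The integer $N_S(t)$ can be computed deterministically in $\tO(nt)$ time and
space polynomial in $n$ and $\log t$. In particular, subset sum can be decided
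deterministically within these bounds.
\end{theorem}

\begin{proof}
If $P>t$, use the counting algorithm of Koiliaris and Xu \cite{KX}. It takes
$\tO(nt)$ time, and hence $\tO(nP)$ space. Otherwise apply
Theorem~\ref{thm:modp} to $n$ distinct primes in $(P,2P]$, one after another.
Their product exceeds $2^n$, so the Chinese remainder theorem determines
$N_S(t)$.
\end{proof}

To count the subsets whose sum is \emph{at most} $t$, add the elements
$1,2,4,\dots,2^{\floor{\log t}}$ to $S$. They represent each deficit in $[0,t]$
in exactly one way. In a weighted voting game with quota $t$, a voter of weight
$x$ is decisive for the coalitions of other voters whose weight lies in
$[t-x,t-1]$. The number of these coalitions is the raw Banzhaf index of the
voter, and it is a difference of two such counts. So it too can be computed
exactly in $\tO(nt)$ time and polynomial space.

\subsection{Several constraints.}

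The method extends to vectors. Here $\tO$ hides factors polylogarithmic in $n$
and in the coordinates of the target.

\begin{theorem}\label{thm:vectors}
Fix $d$. Given $n$ vectors in $\mathbb{Z}_{\ge0}^d$ and a target
$\mathbf t\in\mathbb{Z}_{>0}^d$, a randomized algorithm decides, with one-sided
error, whether some subset sums to $\mathbf t$ in $\tO(n^{24}+t_1\cdots t_d)$
time and $\tO(n^{24})$ space.
\end{theorem}

\begin{proof}
Discard zero vectors and vectors that exceed $\mathbf t$ in some coordinate.
Define $\|\mathbf x\|=\max_k x_k/t_k$, and work in $\Q[[y_1,\dots,y_d]]$ modulo
the ideal generated by $y_1^{t_1+1},\dots,y_d^{t_d+1}$.

Keep the binomials $1+\mathbf y^{\mathbf x}$ with $\|\mathbf x\|\le1/n$. Their
product has degree at most $t_k$ in $y_k$. The logarithm of the product of the
other binomials has at most $n^2$ terms that survive modulo the ideal. For
$0\le\ell\le\log n$, let $G_\ell$ collect the terms whose exponent vector has
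norm in $(2^{-\ell-1},2^{-\ell}]$.

In a product of more than $k_\ell=d\,2^{\ell+1}$ terms of $G_\ell$, the exponent
vector $\mathbf e$ satisfies $\sum_k e_k/t_k>d$, so the product lies in the
ideal. Hence $\exp(G_\ell)$ may be replaced by $E_{k_\ell}(G_\ell)$, whose degree
in $y_k$ is at most $2d\,t_k$. All denominators are products of integers of size
$O(n)$.

The resulting polynomial has the number of solutions as its coefficient of
$\mathbf y^{\mathbf t}$. Its degree in $y_k$ is less than some
$T_k=O(t_k\log n)$ with $T_k>t_k$. The substitution $y_k=y^{T_1\cdots T_{k-1}}$
keeps its monomials distinct. Put $T=T_1\cdots T_d$. Modulo any prime
$p>c'(n^{24}+n\log^2T)$, where $c'$ is a large constant depending on $d$, the
result is a $p$-compact formula of degree less than $T$. Apply
Theorem~\ref{thm:extract} with a random prime of this order, as in the proof of
Theorem~\ref{thm:main}.
\end{proof}

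For example, the vectors $(x,1)$ for $x\in S$ let us decide whether exactly $k$
elements of $S$ add up to $t$, in $\tO(n^{24}+kt)$ time and polynomial space.

\subsection{Limitations and open problems.}

The exponent $24$ comes from one place, the requirement $b^2\le N^{1/6}$ in
Lemma~\ref{lem:geometric}. If that lemma held for $b\le p^{1/C}$, with $C\ge2$,
the space in Theorem~\ref{thm:main} would drop to $\tO(n^C)$. We do not know
whether $\tO(n)$ space suffices.

Polylogarithmic working space looks much harder. Given two lists of $n$ integers
in $[1,U-1]$, take the element $3U+a$ for each $a$ in the first list and the
element $5U-b$ for each $b$ in the second. The target $8U$ is attainable exactly
when the lists intersect. So for $U=O(n)$, such an algorithm would test two
read-only lists for disjointness in near-linear time and polylogarithmic space,
which we do not know how to do.

Finally, our algorithm decides and counts, but it does not output a solution.
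Self-reduction finds a solution with $k$ elements using $\tO(k)$ calls to it. We
leave open whether a solution can be found in near-linear time and polynomial
space, and whether Theorem~\ref{thm:main} can be derandomized.

\begin{thebibliography}{99}\small

\bibitem{ABHS}
A.~Abboud, K.~Bringmann, D.~Hermelin and D.~Shabtay.
SETH-based lower bounds for subset sum and bicriteria path.
\emph{ACM Trans. Algorithms}, 18(1), 2022.

\bibitem{AKS}
M.~Agrawal, N.~Kayal and N.~Saxena.
PRIMES is in P. \emph{Ann. of Math.}, 160(2), 2004.

\bibitem{Bellman}
R.~Bellman. \emph{Dynamic Programming}. Princeton University Press, 1957.

\bibitem{BrentKung}
R.~P. Brent and H.~T. Kung.
Fast algorithms for manipulating formal power series.
\emph{J. ACM}, 25(4), 1978.

\bibitem{Bringmann}
K.~Bringmann.
A near-linear pseudopolynomial time algorithm for subset sum.
In \emph{Proc. SODA}, 2017.

\bibitem{Chan}
T.~M. Chan.
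Derandomizing pseudopolynomial algorithms for subset sum.
arXiv:2601.01390, 2026.

\bibitem{CMZ}
L.~Chen, Y.~Mao and G.~Zhang.
Subset sum and integer programming feasibility test in near-optimal time.
arXiv:2610.12953, 2026.

\bibitem{Coppersmith}
D.~Coppersmith.
Rapid multiplication of rectangular matrices.
\emph{SIAM J. Comput.}, 11(3), 1982.

\bibitem{GG}
J.~von zur Gathen and J.~Gerhard.
\emph{Modern Computer Algebra}. Cambridge University Press, third edition, 2013.

\bibitem{JinMao}
C.~Jin and X.~Mao.
Subset sum in almost-linear time. arXiv:2610.20742, 2026.

\bibitem{JVW}
C.~Jin, N.~Vyas and R.~Williams.
Fast low-space algorithms for subset sum. In \emph{Proc. SODA}, 2021.

\bibitem{JinWu}
C.~Jin and H.~Wu.
A simple near-linear pseudopolynomial time randomized algorithm for subset sum.
In \emph{Proc. SOSA}, 2019.

\bibitem{Kane}
D.~M. Kane. Unary subset-sum is in logspace. arXiv:1012.1336, 2010.

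\bibitem{KX}
K.~Koiliaris and C.~Xu.
A faster pseudopolynomial time algorithm for subset sum.
In \emph{Proc. SODA}, 2017. arXiv:1507.02318.

\bibitem{LN}
D.~Lokshtanov and J.~Nederlof.
Saving space by algebraization. In \emph{Proc. STOC}, 2010.

\bibitem{Matousek}
J.~Matou\v{s}ek.
Computing dominances in $E^n$. \emph{Inform. Process. Lett.}, 38(5), 1991.

\bibitem{Shoup}
V.~Shoup.
New algorithms for finding irreducible polynomials over finite fields.
\emph{Math. Comp.}, 54(189), 1990.

\bibitem{Williams}
R.~Williams.
Faster all-pairs shortest paths via circuit complexity.
\emph{SIAM J. Comput.}, 47(5), 2018.

\end{thebibliography}
\end{document}
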